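\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\rx}{\mathring x}
\newcommand{\xs}{x^\ast}
\newcommand{\fs}{f^\ast}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title{Superlinear Convergence for Nonsmooth Problems\\ via Fitted Euler Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a piecewise smooth function of $n$ variables can be minimized with local superlinear convergence from nothing but its values and one gradient per evaluation point. The only hypothesis on the minimizer is quadratic growth. The error bound is squared after $\cO(n^3)$ evaluations, however many pieces there are, and all subproblems are convex. The same method converges superlinearly on decomposable functions with quadratic growth, such as largest eigenvalues, and at every local minimizer of almost every linear perturbation of a Lipschitz subanalytic function. As an application we solve piecewise smooth equations, including singular ones, without solving any piecewise linear system. Finally, we derive a variant that uses function values alone.
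\end{abstract}

\section{Introduction}

Griewank, Streubel, Lehmann, Radons and Hasenfelder \cite{source} solve piecewise smooth equations $F(x)=0$ by successive piecewise linearization. Their iterations converge superlinearly if the piecewise linear model at the root is locally bijective, a condition relaxed to openness in \cite{open}. Each step calls for the nearest root of a piecewise linear system, which is NP-hard to find in general. For minimization, successive piecewise linearization converges quadratically to sharp minimizers, and linearly under kink qualifications and second order conditions \cite{GW}.

Behind this work stands a question that goes back to the 1970s, see \cite{fiction}: can a nonsmooth problem be solved at the speed of Newton's method, with tractable steps and without prior knowledge of its kinks? We answer it affirmatively for a locally Lipschitz function $f$ with a minimizer $\xs$ of \textbf{quadratic growth},
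\begin{equation}\label{QG}
 f(x)-\fs\;\ge\;\mu\,\|x-\xs\|^2\quad\text{near }\xs,\qquad \fs\equiv f(\xs),\quad \mu>0 .
\end{equation}
An \emph{evaluation} returns $f(x)$ and a single generalized gradient. The value $\fs$ is not known. One and the same method yields the following results.

\begin{itemize}
\item If $f$ is a continuous selection of finitely many $C^3$ functions, then $\cO(n^3\log\log(1/\varepsilon))$ evaluations locate $\xs$ up to $\varepsilon$ from any sufficiently good start. The implied constant is absolute. Convexity, kink qualifications and strict complementarity are not required. In particular, $F(x)=0$ can be solved at this rate whenever $\|F(x)\|\ge\mu\|x-\xs\|^2$.
\item If $f$ is decomposable in the sense of Shapiro \cite{shapiro}, then $\cO(n^2\log\log(1/\varepsilon))$ evaluations suffice, again under \eqref{QG} alone.
\item If $f_0$ is any locally Lipschitz subanalytic function, then for almost every $v$ the latter bound holds at every local minimizer of $f_0(x)-v^\top x$. Here the constant depends on a H\"older exponent.
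\end{itemize}
At the price of a factor $n+1$ and a small failure probability, the gradients can be dispensed with.

\subsection*{Earlier Work}

For first order methods in the third setting, the best rate known to us is the nearly linear one of Davis and Jiang \cite{DJ}. Unlike ours, it does not depend on the dimension. Linear rates for convex piecewise smooth functions are proved in \cite{HL,ZS}.

The superlinear results that we know of need more information or more structure. The $\mathcal{VU}$-algorithm \cite{MS} treats convex functions, relies on suitable Hessian approximations, and counts only serious steps. The methods of Lewis and Wylie \cite{LW} and of Gebken and Ulbrich \cite{GU} use higher derivatives of max-type functions. Charisopoulos and Davis \cite{CD} need only first derivatives, but assume linear growth and knowledge of $\fs$.

Our method rests on Euler's identity for weighted homogeneous functions. Jacobson and Oksman \cite{JO} already fitted this identity, with a single scalar weight, to minimize smooth functions. We fit a matrix of weights, which encodes the $\mathcal{VU}$-decomposition of \cite{LOS}. The choice of the most optimistic fit, and the determinant argument that bounds the number of wrong fits, are borrowed from the theory of linear bandits \cite{DHK,RV}.

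\subsection*{Content and Structure}

Section 2 introduces Euler fields and the three function classes. Section 3 shows how accurately Euler's identity holds on them. The method is defined and analyzed in Section 4. Section 5 removes the need for gradients and for parameters. Examples and final remarks follow in Sections 6 and 7.

\subsection*{Preliminary Remarks}

Norms are Euclidean unless marked otherwise. We write $P_W$ for the orthogonal projector onto a subspace $W$ and $\partial f$ for Clarke's subdifferential \cite{clarke}. Throughout, $\cD$ is a small closed ball about $\xs$ on a neighborhood of which $f$ is Lipschitz and satisfies \eqref{QG}. Arithmetic is exact, and convex subproblems are solved exactly.

\section{Euler Fields and Function Classes}

For a subspace $W\subset\R^n$ let
\[ A_W\;\equiv\;\tfrac12\,(I+P_W)\,. \]
We call $x\mapsto A_W(x-\xs)$ an \textbf{Euler field}. It has weight $1$ along $W$, where $f$ is expected to behave linearly, and weight $\frac12$ along $W^\perp$, where $f$ is expected to behave quadratically. Consider for instance $f(x)=|x_2-x_1^2|+x_1^2$ with $\xs=0$ and $W$ the second axis. On both sides of the curved kink one has
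\begin{equation}\label{euler}
 f(x)-\fs\;=\;\nabla f(x)^\top A_W\,(x-\xs)\,.
\end{equation}
This identity does not refer to the active piece. Moreover, it is \emph{linear} in the $\cO(n^2)$ unknowns $A_W$, $A_W\xs$ and $\fs$.

\subsection*{Defining Relations for the Three Classes}

Let $G(x)$ denote the set of vectors that an evaluation at $x\in\cD$ may return. Besides \eqref{QG} we assume one of the following.

\begin{itemize}
\item[(P)] \emph{Piecewise smooth functions.} There is a finite family $\Psi$ of $C^3$ functions with $\psi(\xs)=\fs$ such that at each point $f$ agrees with at least one of them. Here $G(x)=\{\nabla\psi(x):\psi\in\Psi,\ \psi(x)=f(x)\}$.

\item[(C)] \emph{Decomposable functions.} We have $f=\fs+h\circ c$, where $c$ is a $C^3$ map into some $\R^m$ with $c(\xs)=0$, and $h:\R^m\to\R$ is convex and positively homogeneous. Here $G=\partial f$.

\item[(E)] \emph{Functions with an approximate Euler identity.} We have $G=\partial f$, and there are a subspace $V$ and constants $C$ and $\gamma\in(0,1]$ such that for $x\in\cD$, $d=x-\xs$ and $g\in G(x)$
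\begin{equation}\label{E}
 |f(x)-\fs-g^\top A_Vd|\le C\|d\|^\gamma\,(f(x)-\fs),\qquad \|g-P_Vg\|\le C\|d\|\,.
\end{equation}
\end{itemize}
In the cases (P) and (C) we set $\gamma\equiv1$. The method is told neither which case applies nor what $\Psi$, $h$, $c$ or $V$ are.

Every continuous selection of finitely many $C^3$ functions is locally of the form (P), since pieces that are inactive at $\xs$ can be discarded. In case (C) we put
\[ \Psi\;\equiv\;\{\fs+\lambda^\top c\;:\;\lambda\in\partial h(0)\}\,. \]
By the chain rule $\partial f(x)=c'(x)^\top\partial h(c(x))$. Each $\lambda\in\partial h(y)$ lies in the compact set $\partial h(0)$ and satisfies $\lambda^\top y=h(y)$. Hence (P) and (C) share the following property:
\begin{equation}\label{piece}
 \text{each } g\in G(x) \text{ equals } \nabla\psi(x) \text{ for some } \psi\in\Psi \text{ with } \psi(x)=f(x).
\end{equation}
In both cases all $\psi\in\Psi$ satisfy $\psi(\xs)=\fs$ and are uniformly bounded in $C^3(\cD)$.

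\subsection*{Evaluation Procedures}

As in \cite{source}, let $f$ be computed by a straight line program. Suppose that its elementals are of class $C^3$, except for $s$ absolute values $|z_i|$. Consider the signatures $\sigma\in\{-1,0,1\}^s$ with $\sigma_i=\sign z_i(\xs)$ whenever $z_i(\xs)\neq0$. Replacing each $|z_i|$ by $\sigma_iz_i$ changes no intermediate value at $\xs$. It therefore defines a $C^3$ function $\psi_\sigma$ near $\xs$ with $\psi_\sigma(\xs)=\fs$.

For $x$ near $\xs$, the vector $\sigma=\sign z(x)$ is such a signature, and $\psi_\sigma(x)=f(x)$. The ordinary reverse mode of algorithmic differentiation returns $\nabla\psi_\sigma(x)$ at a constant multiple of the cost of $f$ \cite{book}. Thus (P) holds. It does not matter whether the returned vector belongs to $\partial f(x)$.

\section{Approximation Properties}

In the cases (P) and (C) the identity \eqref{euler} is a consequence of the trapezoidal rule.

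\begin{lemma}\label{trapez}
In the cases (P) and (C) there is a constant $C$ with the following property. If $\psi\in\Psi$ and $W$ is a subspace containing $\nabla\psi(\xs)$, then for $x=\xs+d\in\cD$
\begin{align*}
 |\psi(x)-\fs-\nabla\psi(x)^\top A_Wd|&\;\le\;C\left(\|d\|\,\|P_Wd\|+\|d\|^3\right),\\
 \|(I-A_W)\nabla\psi(x)\|&\;\le\;C\|d\|\,.
\end{align*}
\end{lemma}

\begin{proof}
Put $p=\nabla\psi(\xs)$ and $g=\nabla\psi(x)$, so that $g-p=\cO(\|d\|)$. The trapezoidal rule gives $\psi(x)-\fs=\frac12(g+p)^\top d+\cO(\|d\|^3)$. Since $p^\top d=p^\top P_Wd$, it follows that
\[ \psi(x)-\fs-g^\top A_Wd\;=\;\tfrac12\,(p-g)^\top P_Wd+\cO(\|d\|^3)\,. \]
The second estimate follows from $(I-A_W)p=0$.
\end{proof}

\subsection*{Generic Minimizers}

Next we show that \eqref{QG} and (E) describe the typical minimizer. The structure established in the first two parts of the proof is known from \cite{DIL,DDJ}. We derive it in the form needed for the third part.

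\begin{proposition}\label{generic}
Let $f_0:\R^n\to\R$ be locally Lipschitz and subanalytic. For Lebesgue almost every $v\in\R^n$, each local minimizer $\xs$ of $f(x)=f_0(x)-v^\top x$ satisfies \eqref{QG} and (E).
\end{proposition}

\begin{proof}
It suffices to treat minimizers in a fixed open ball. There $f_0$ is definable in the polynomially bounded o-minimal structure of globally subanalytic sets \cite{DM}.

\emph{Stratification.} The graph of $f_0$ has a finite stratification into definable $C^3$ manifolds that satisfies Verdier's condition (w), and hence Whitney's condition (b) \cite{verdier,loi}. Since $f_0$ is Lipschitz, the strata project to $C^3$ manifolds on which $f_0$ is $C^3$. Let $M$ be the one containing $\xs$.

Take $y\in M$ and a point $x$ in an open stratum, both within a small distance $t$ of $\xs$, and let $g=\nabla f(x)$. The vector $(g,-1)$ is bounded and normal to the graph of $f$. The two conditions thus give
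\begin{align}
 |g^\top\tau-(f|_M)'(y)\,\tau|&\;\le\;C\|x-y\|\,\|\tau\|\qquad\text{for }\tau\in T_yM,\label{verd}\\
 |f(x)-f(y)-g^\top(x-y)|&\;\le\;\omega(t)\,\|x-y\|\,,\label{whit}
\end{align}
with $\omega(t)\to0$ as $t\to0$. The left hand sides do not depend on $v$. If $M$ itself is open, both estimates follow from Taylor's theorem. The smallest admissible $\omega$ is definable, so $\omega(t)=\cO(t^\gamma)$ for some $\gamma\in(0,1]$.

For arbitrary $x$, the set $\partial f(x)$ is the convex hull of limits of gradients taken in open strata \cite[Thm.~2.5.1]{clarke}. Hence \eqref{verd} and \eqref{whit} extend to all $x$ near $\xs$ and all $g\in\partial f(x)$.

\emph{Growth.} We exclude two null sets of vectors $v$. First, by Sard's theorem, for almost every $v$ the restriction of $f$ to each stratum has only nondegenerate critical points.

Second, for $y\in M$ the Fr\'echet subdifferential of $f_0$ at $y$ is a convex subset of the affine space $\nabla(f_0|_M)(y)+(T_yM)^\perp$. Its boundary in that space has dimension less than $n-\dim M$. The union of these boundaries over $y\in M$ is a definable set of dimension less than $n$. We exclude it for each stratum $M$.

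Now normalize $\xs=0$ and $\fs=0$, and put $U=T_0M$, $V=U^\perp$. As $0$ is a minimizer, the zero vector is a Fr\'echet subgradient of $f$ there. By the second exclusion, so are small positive and negative multiples of the vectors in a basis of $V$. Hence $f(\nu)\ge c_1\|\nu\|$ for small $\nu\in V$, with $c_1>0$.

Locally $M=\{u+m(u):u\in U\}$, where $m$ is a $C^3$ map into $V$ with $m(0)=0$ and $m'(0)=0$. Put $\chi(u)=f(u+m(u))$. By the first exclusion, $\chi(u)\ge c_2\|u\|^2$ with $c_2>0$. Write
\[ x=y+\nu,\qquad y=u+m(u),\qquad \nu\in V. \]
For fixed $\nu$, the function $u\mapsto f(u+m(u)+\nu)-\chi(u)$ has Lipschitz constant $\cO(\|\nu\|)$, by \eqref{verd} and the chain rule. Comparing with $u=0$, we get for small $x$
\begin{equation}\label{growth}
 f(x)\;\ge\;\chi(u)+f(\nu)-\cO(\|\nu\|\|u\|)\;\ge\;c_2\|u\|^2+\tfrac12c_1\|\nu\|\,.
\end{equation}
This implies \eqref{QG}.

\emph{Euler's identity.} The vector $\tau=u+m'(u)u$ lies in $T_yM$. Both $m$ and $\chi$ vanish at $0$ together with their first derivatives, so
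\[ m(u)=\tfrac12m'(u)u+\cO(\|u\|^3),\qquad \chi(u)=\tfrac12\chi'(u)u+\cO(\|u\|^3)\,. \]
Consequently $A_Vx=\nu+m(u)+\frac12u=\nu+\frac12\tau+\cO(\|u\|^3)$. For $g\in\partial f(x)$, the estimates \eqref{whit} and \eqref{verd} give
\begin{align*}
 g^\top\nu&=f(x)-\chi(u)+\cO(\|x\|^\gamma\|\nu\|),\\
 \tfrac12\,g^\top\tau&=\chi(u)+\cO(\|\nu\|\|u\|+\|u\|^3)\,.
\end{align*}
Adding these and using \eqref{growth} yields the first part of \eqref{E}. Finally, for a unit vector $w\in U$ apply \eqref{verd} to the tangent vector $w+m'(u)w$. This gives $g^\top w=\cO(\|u\|+\|\nu\|)=\cO(\|x\|)$, which is the second part.
\end{proof}

\section{A Newton Type Method by Successive Fitting}

We fix a parameter $0<\kappa\le\gamma/7$ and put
\[ D\equiv\tfrac12(n+1)(n+2),\qquad N\equiv\lceil 3D/\kappa\rceil\,. \]
The method proceeds in cycles. A cycle starts from a point $\rx$ and a radius $r\in(0,1)$, and it uses the quantities
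\[ R\equiv r^{1-\kappa},\qquad \eta\equiv r^{\kappa},\qquad \delta\equiv r^{2+3\kappa}. \]
A \emph{sample at $z$} is a triple $(x,f(x),g)$ with
\begin{equation}\label{sample}
 \|x-z\|\le r^3,\qquad \dist(g,G(x))\le r^3 .
\end{equation}
One evaluation at $z$ provides such a triple. The tolerances are needed only in Section 5.

A \emph{fit} is a triple $\theta=(A,b,\ell)\in\R^D$, consisting of a symmetric matrix, a vector and a guess for $\fs$, such that
\begin{equation}\label{base}
 \tfrac12I\preceq A\preceq I,\qquad \|b\|\le r\,.
\end{equation}
Its \emph{center} is $z(\theta)\equiv\rx+A^{-1}b$. Its \emph{residual} on a sample is
\[ \rho(\theta)\;\equiv\;f(x)-\ell-g^\top\bigl(A(x-\rx)-b\bigr)\;=\;f(x)-\ell-g^\top A\,(x-z(\theta))\,, \]
which is an affine function of $\theta$.

\begin{definition}[cycle]\label{cycle}
A cycle consists of three steps.
\begin{enumerate}
\item \emph{Probing.} Sample at $\rx$. For $k=1,\dots,n$ choose an orthonormal basis of $\spn(q_1,\dots,q_{k-1})^\perp$. For each basis vector $e$, sample at $\rx\pm Re$, obtaining gradients $g_\pm$. Put $q_k=g_+-g_-$ for an $e$ that maximizes $e^\top(g_+-g_-)$.

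\item \emph{Fitting.} Perform $n+1$ rounds. Samples taken before the current round are called \emph{old}, and those taken during it \emph{new}. A round repeats the following $N$ times. Find a fit $\theta$ that minimizes $\ell$ subject to
\begin{align}
 |\rho(\theta)|\le r^{1+4\kappa},\quad \|(I-A)g\|&\le r^{1-2\kappa} &&\text{for all old samples,}\label{old}\\
 |\rho(\theta)|&\le\eta\,(f(x)-\ell)+\delta &&\text{for all new samples,}\label{new}
\end{align}
and sample at $z(\theta)$. If no fit is feasible, the round ends.

\item \emph{Update.} Return a sampled point $x_+$ of least function value and the radius $r_+=r^{1+\kappa/2}$.
\end{enumerate}
\end{definition}

Each subproblem is a semidefinite program in $D$ variables. Its feasible set is compact, because \eqref{old} bounds $\ell$. A cycle takes at most $1+2n^2+(n+1)N$ samples.

From now on we assume $\|\rx-\xs\|\le r$. The symbol $\cO$ refers to $r\to0$. Its constants may depend on $f$, $n$ and $\kappa$, but not on $\rx$ or on any choice made during the cycle. All centers lie within $3r$ of $\xs$, all sampled points lie within $\cO(R)$ of $\xs$, and all sampled gradients are bounded.

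Every subspace $W$ defines a fit
\[ \theta_W\;\equiv\;\bigl(A_W,\;A_W(\xs-\rx),\;\fs\bigr) \]
with center $\xs$. We call a round \emph{consistent} if some $\theta_W$ satisfies \eqref{old} for all its old samples and \eqref{new} for all its new samples. We will show that, for small $r$,
\begin{itemize}
\item the old samples confine the centers in the directions of the known gradients,
\item at least one round is consistent,
\item a consistent round finds a point whose value is within $r^{2+2\kappa}$ of $\fs$.
\end{itemize}

In the cases (P) and (C), property \eqref{piece} lets us attach to each sample a function $\psi\in\Psi$ with $\psi(x)=f(x)$ and $\|g-\nabla\psi(x)\|\le r^3$. We call $p\equiv\nabla\psi(\xs)$ the \emph{limit gradient} of the sample. By Taylor's theorem,
\begin{equation}\label{taylor}
 g=p+\cO(R),\qquad f(x)-\fs=g^\top(x-\xs)+\cO(R^2)\,.
\end{equation}

\begin{lemma}[confinement of the centers]\label{confine}
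Assume (P) or (C), and consider a sample with limit gradient $p$.
\begin{enumerate}
\item[(i)] For small $r$, the fit $\theta_W$ satisfies \eqref{old} on this sample whenever $p\in W$.
\item[(ii)] Every fit $\theta$ that satisfies \eqref{old} on this sample has
\[ p^\top(z(\theta)-\xs)\;=\;\ell-\fs+\cO(r^{1+4\kappa})\,. \]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{trapez} we have $\rho(\theta_W)=\cO(r^{2-2\kappa})$ and $(I-A_W)g=\cO(r^{1-\kappa})$. Since $2-2\kappa>1+4\kappa$, this proves (i).

For (ii) write $z=z(\theta)$. The second constraint in \eqref{old}, followed by \eqref{taylor}, gives
\begin{align*}
 \rho(\theta)&=f(x)-\ell-g^\top(x-z)+\cO(r^{1-2\kappa}R)\\
 &=\fs-\ell+p^\top(z-\xs)+\cO(r^{2-3\kappa})\,.
\end{align*}
Now use the first constraint and $2-3\kappa\ge1+4\kappa$.
\end{proof}

\begin{lemma}[existence of a consistent round]\label{consistent}
For small $r$ at least one round is consistent. In the cases (C) and (E) the first round is consistent.
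\end{lemma}

\begin{proof}
\emph{Case (E).} Take $W=V$. On old samples, \eqref{E} and \eqref{sample} give $\rho(\theta_V)=\cO(R^{1+\gamma})$ and $(I-A_V)g=\cO(R)$. Since $(1-\kappa)(1+\gamma)\ge1+5\kappa$, this implies \eqref{old}. On new samples we have
\[ |\rho(\theta_V)|\;\le\;\cO(r^\gamma)\,(f(x)-\fs)+\cO(r^4)\,, \]
which implies \eqref{new}.

For the other two cases we first make an observation. Suppose a new sample is taken at a center $z$, its limit gradient lies in $W$, and
\begin{equation}\label{valley}
 P_W(z-\xs)=\cO(r^{1+4\kappa})\,.
\end{equation}
Then Lemma \ref{trapez} gives $\rho(\theta_W)=\cO(r^{2+4\kappa}+r^3)$. This is less than $\delta$ for small $r$, so $\theta_W$ satisfies \eqref{new} on that sample.

\emph{Case (C).} Let $B=c'(\xs)$ and $K=B^\top\partial h(0)$. The compact convex set $K$ contains all limit gradients, and its support function is $d\mapsto h(Bd)$. This function is nonnegative because $\xs$ is a minimizer, so $0\in K$. Take $W=\spn K$. Then $K$ has interior points relative to $W$, and there is a $c_0>0$ with
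\[ h(Be)+h(-Be)\;\ge\;c_0\|P_We\|\qquad\text{for all } e\in\R^n. \]
By Lemma \ref{confine}(i) it remains to prove \eqref{valley}.

At a probe we have $x-\xs=\pm Re+\cO(r)$ and $f(x)-\fs=h(B(x-\xs))+\cO(R^2)$. Comparing with \eqref{taylor} and dividing by $R$, we find
\[ e^\top(g_+-g_-)\;=\;h(Be)+h(-Be)+\cO(r^\kappa)\,. \]
Let $k\le\dim W$ and $S=\spn(q_1,\dots,q_{k-1})$. Then $W\cap S^\perp$ contains a unit vector. Hence one of the chosen basis vectors of $S^\perp$ has $\|P_We\|\ge1/\sqrt n$. By the choice of $q_k$ we obtain $\dist(q_k,S)\ge c_0/(2\sqrt n)$ for small $r$. The Gram determinant of $q_1,\dots,q_{\dim W}$ is therefore bounded away from zero.

Let $q_k^\ast\in W$ be the difference of the limit gradients of the two samples that define $q_k$. Then $q_k^\ast=q_k+\cO(R)$. Thus the vectors $q_k^\ast$ with $k\le\dim W$ form a basis of $W$ whose dual basis is uniformly bounded. Subtracting two instances of Lemma \ref{confine}(ii) shows that $(q_k^\ast)^\top(z-\xs)=\cO(r^{1+4\kappa})$ for the center $z$ of every feasible fit. This proves \eqref{valley}.

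\emph{Case (P).} Consider the affine hull of the limit gradients of all samples taken so far. It is nonempty after probing and can grow at most $n$ times. Hence there is a round during which it does not change. Let $W$ be its linear span in that round. By Lemma \ref{confine}(i), $\theta_W$ satisfies \eqref{old}.

We prove \eqref{new} by induction over the samples of the round. Suppose $\theta_W$ is feasible when the fit $\theta$ with center $z$ is chosen. Then $\ell\le\fs$. The limit gradient $p$ of the resulting sample is an affine combination of old limit gradients. The coefficients can be taken uniformly bounded, because all these vectors belong to the fixed finite set $\{\nabla\psi(\xs):\psi\in\Psi\}$. Lemma \ref{confine}(ii) therefore yields
\[ 0\;\le\;f(x)-\fs\;=\;p^\top(z-\xs)+\cO(r^2)\;=\;\ell-\fs+\cO(r^{1+4\kappa})\,. \]
Together with $\ell\le\fs$ this shows $\ell-\fs=\cO(r^{1+4\kappa})$. By Lemma \ref{confine}(ii) again, the inner product of $z-\xs$ with every old limit gradient is $\cO(r^{1+4\kappa})$. These gradients span $W$ and come from a fixed finite set, so \eqref{valley} follows. This completes the induction.
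\end{proof}

\begin{lemma}[progress in a consistent round]\label{progress}
For small $r$, every consistent round contains a sample with $f(x)-\fs\le r^{2+2\kappa}$.
\end{lemma}

\begin{proof}
Since $\theta_W$ remains feasible, the round produces $N$ fits $\theta_t=(A_t,b_t,\ell_t)$. Denote the sampled points by $x_t$ and the corresponding residuals by $\rho_t$. The feasible sets shrink, so $\ell_1\le\dots\le\ell_N\le\fs$. If the assertion fails, then
\[ \Delta_t\;\equiv\;f(x_t)-\ell_t\;>\;r^{2+2\kappa}\;=\;\delta/\eta\qquad\text{for all } t. \]
Because $x_t$ is within $r^3$ of the center of $\theta_t$, we have $\rho_t(\theta_t)=\Delta_t+\cO(r^3)$. On the other hand, \eqref{new} gives
\[ |\rho_t(\theta)|\;\le\;\eta\Delta_t+\delta\;\le\;2\eta\Delta_t\qquad\text{for }\theta\in\{\theta_{t+1},\dots,\theta_N,\theta_W\}\,. \]
Let $a_t\in\R^D$ be the gradient of the affine function $\rho_t/\Delta_t$, and let $w_t=\theta_t-\theta_W$. For small $r$ we obtain
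\[ a_t^\top w_t\ge\tfrac12,\qquad |a_i^\top w_t|\le4\eta\quad(i<t),\qquad a_t=\cO(\eta/\delta),\qquad w_t=\cO(1)\,. \]
Define $H_t=I+\eta^{-2}\sum_{i\le t}a_ia_i^\top$. Then $w_t^\top H_{t-1}w_t\le\|w_t\|^2+16N=\cO(1)$. By the Cauchy--Schwarz inequality,
\[ a_t^\top H_{t-1}^{-1}a_t\;\ge\;\frac{(a_t^\top w_t)^2}{w_t^\top H_{t-1}w_t}\;\ge\;c_0 \]
for a constant $c_0>0$ that does not depend on $r$. Hence
\[ \det H_N\;=\;\prod_{t=1}^N\bigl(1+\eta^{-2}a_t^\top H_{t-1}^{-1}a_t\bigr)\;\ge\;c_0^N r^{-2\kappa N}\;\ge\;c_0^N r^{-6D}. \]
But $\|H_N\|=\cO(\delta^{-2})$, so $\det H_N=\cO(r^{-(4+6\kappa)D})$. As $4+6\kappa<6$, this is a contradiction for small $r$.
\end{proof}

\begin{theorem}[convergence rates]\label{main}
Let $f$ satisfy \eqref{QG} and one of (P), (C), (E), and let $0<\kappa\le\gamma/7$. There is an $\bar r>0$ such that, whenever $\|x_0-\xs\|\le r_0\le\bar r$ and $r_0>0$, the points produced by successive cycles satisfy
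\[ \|x_k-\xs\|\;\le\;r_k\;=\;r_0^{\,(1+\kappa/2)^k}\qquad\text{for all }k\ge0\,. \]
Up to an absolute constant factor, an accuracy $\varepsilon\le\frac1{16}$ is reached within
\[ \kappa^{-2}\,n^3\,\log\log(1/\varepsilon) \]
evaluations. In the cases (C) and (E) one round per cycle suffices, which replaces $n^3$ by $n^2$.
\end{theorem}

\begin{proof}
Choose $\bar r\le\frac13$ so small that $\bar r^\kappa\le\mu$, all samples lie in $\cD$, and Lemmas \ref{consistent} and \ref{progress} apply for all $r\le\bar r$. A cycle started with $\|\rx-\xs\|\le r\le\bar r$ then returns a point with
\[ \mu\|x_+-\xs\|^2\;\le\;f(x_+)-\fs\;\le\;r^{2+2\kappa}\;\le\;\mu\,r_+^2\,. \]
The error bound follows by induction. It falls below $\varepsilon$ after at most $\lceil\log\log(1/\varepsilon)/\log(1+\kappa/2)\rceil$ cycles. Each cycle takes at most $1+2n^2+(n+1)N$ evaluations, or $1+2n^2+N$ with a single round.
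\end{proof}

In the cases (P) and (C) one may take $\kappa=\frac17$. Since $(15/14)^{11}>2$, eleven cycles then square the error bound. Theorem \ref{main} and Proposition \ref{generic} give the results on minimization stated in the introduction. For equations we obtain the following.

\begin{corollary}[piecewise smooth equations]\label{equations}
Let $F:\R^n\to\R^m$ be given by an evaluation procedure with $C^3$ elementals and absolute values. Suppose $F(\xs)=0$ and $\|F(x)\|\ge\mu\|x-\xs\|^2$ near $\xs$. Then Theorem \ref{main} applies with $\kappa=\frac17$ to $f=\|F\|_1$, where each evaluation consists of one forward and one reverse sweep.
\end{corollary}

\begin{proof}
The function $f$ has an evaluation procedure of the same kind, so it satisfies (P) by Section 2. Condition \eqref{QG} holds by assumption.
\end{proof}

Under the hypotheses of \cite{source} or \cite{open}, the point $\xs$ is an isolated root of the piecewise linear model at $\xs$. That model then grows linearly and differs from $F$ by $\cO(\|x-\xs\|^2)$. Hence $\|F\|$ grows linearly as well, which is more than the corollary requires.

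\section{Derivative Free and Parameter Free Implementation}

Secant slopes can replace the gradients if they are taken at a randomly displaced point. To sample at $z$, draw $x$ uniformly from the cube $z+[-r^4,r^4]^n$ and set
\begin{equation}\label{secant}
 g_i\;\equiv\;\frac{f(x+r^8e_i)-f(x)}{r^8}\,,\qquad i=1,\dots,n,
\end{equation}
where the $e_i$ are the coordinate vectors.

\begin{corollary}[function values only]
Assume \eqref{QG} and either (P), or (C), or (E) with $f$ subanalytic. If all samples are generated by \eqref{secant}, then the error bound of Theorem \ref{main} holds for all $k$ with probability at least $1-\cO(r_0)$. Each sample costs $n+1$ function values.
\end{corollary}

\begin{proof}
Almost everywhere $f$ is differentiable with $\nabla f(x)\in G(x)$. In case (P) this holds because $\nabla f=\nabla\psi$ almost everywhere on $\{f=\psi\}$.

Next, there is a constant $T$ such that, on every line segment near $\xs$ parallel to $e_i$, the derivative $\partial_if$ agrees almost everywhere with a function of variation at most $T$. In the cases (P) and (C) this holds because $f$ is locally a difference of convex functions. For (C) we have $f=\max_{\psi\in\Psi}\psi$ with uniformly bounded Hessians. For (P) we use that a continuous selection of finitely many differences of convex functions is again such a difference \cite{VZ}. For subanalytic $f$, the function $\partial_if$ is bounded and has a uniformly bounded number of monotonicity intervals on these segments \cite{DM}.

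The $L^1$ distance between a function of variation at most $T$ and its translate by $\tau$ is at most $T|\tau|$. Averaging over $0\le\tau\le r^8$ and applying Fubini's theorem, we get
\[ \mathbb E\,|g_i-\partial_if(x)|\;\le\;T\,r^8/(2r^4)\,. \]
By Markov's inequality, \eqref{sample} fails with probability $\cO(r)$ for small $r$, conditionally on the past. The number of samples per cycle is fixed, and $\sum_kr_k=\cO(r_0)$. A union bound completes the proof.
\end{proof}

The constants $\gamma$ and $\bar r$ need not be known if some slower method is available that converges at all. For convex functions the subgradient method will do.

\begin{corollary}[acceleration without parameters]
Let $f:\R^n\to\R$ satisfy \eqref{QG} and one of (P), (C), (E) at a global minimizer $\xs$ to which every minimizing sequence converges. Suppose a sequence $y_j\to\xs$ is supplied. Then one can compute points whose distance to $\xs$ after $T$ evaluations is at most $\exp(-\exp(cT^{1/5}))$, for some $c>0$ and all large $T$, without knowing any constant of $f$.
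\end{corollary}

\begin{proof}
In phase $j$, run $j$ cycles from $y_j$ for each pair $(a,b)\in\{1,\dots,j\}^2$, with $r_0=2^{-a}$ and $\kappa=1/(7b)$. Always retain the best point found so far. The first $j$ phases take $\cO(n^3j^5)$ evaluations. Some fixed pair $(a,b)$ meets the conditions of Theorem \ref{main} in all late phases. After phase $j$ the best value is therefore within $\cO(2^{-(1+\kappa/2)^j})$ of $\fs$. The best point eventually lies in $\cD$, where \eqref{QG} gives the assertion.
\end{proof}

\section{Examples}

The function $f(x)=\max(x_1,0)+\|x\|^2$ satisfies \eqref{QG}, (P) and (C) at the origin, but strict complementarity fails. It does not satisfy (E). Indeed, the gradients for $x_1>0$ force $e_1\in V$. At $x=-te_1$ we then have $f(x)=t^2$, whereas $g^\top A_Vx=2t^2$. Thus Euler's identity can be wrong to leading order away from $V^\perp$. This is why old samples enter with a coarser tolerance and serve to confine the centers.

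The system $F(x)=(|x_1x_2|,\;x_1^2-x_2^2)$ satisfies $\|F(x)\|_1\ge\frac12\|x\|^2$, so Corollary \ref{equations} applies. Its piecewise linearization at the root vanishes identically, so the convergence theorems of \cite{source,open} do not.

The largest eigenvalue of a symmetric matrix that depends smoothly on $x$ is decomposable at every point \cite{shapiro}. It is in general not piecewise smooth. Theorem \ref{main} covers all its minimizers of quadratic growth, with a number of evaluations per cycle that depends neither on the order of the matrix nor on the multiplicity of the eigenvalue.

\section{Final Remarks}

Superlinear convergence on nonsmooth problems does not require a model of the kinks. It is enough to learn one affine vector field along which all pieces scale alike, and such a field has only $\cO(n^2)$ coefficients.

Theorem \ref{main} is local. The number of evaluations per cycle does not depend on the pieces, but the radius $\bar r$ does, for instance through the distance to inactive kinks. The radius in \cite{source} can extend across such kinks, and our results say nothing about the cost of solving piecewise linear systems in that larger region.

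We have not tested the method numerically. Its cycles are expensive, and the increments in \eqref{secant} were chosen for the proof rather than for floating point arithmetic. It remains open whether a number of evaluations nearly linear in $n$ suffices per cycle, and whether low rank updates can replace the semidefinite programs.

\begin{thebibliography}{99}

\bibitem{CD} V.~Charisopoulos, D.~Davis. A superlinearly convergent subgradient method for sharp semismooth problems. \emph{Math. Oper. Res.} 49 (2024).

\bibitem{clarke} F.~H. Clarke. \emph{Optimization and Nonsmooth Analysis}. Wiley, 1983.

\bibitem{DHK} V.~Dani, T.~P. Hayes, S.~M. Kakade. Stochastic linear optimization under bandit feedback. \emph{Proc. COLT}, 2008.

\bibitem{DDJ} D.~Davis, D.~Drusvyatskiy, L.~Jiang. Active manifolds, stratifications, and convergence to local minima in nonsmooth optimization. arXiv:2108.11832.

\bibitem{DJ} D.~Davis, L.~Jiang. A local nearly linearly convergent first-order method for nonsmooth functions with quadratic growth. \emph{Found. Comput. Math.}; arXiv:2205.00064.

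\bibitem{DM} L.~van den Dries, C.~Miller. Geometric categories and o-minimal structures. \emph{Duke Math. J.} 84 (1996).

\bibitem{DIL} D.~Drusvyatskiy, A.~D. Ioffe, A.~S. Lewis. Generic minimizing behavior in semialgebraic optimization. \emph{SIAM J. Optim.} 26 (2016).

\bibitem{GU} B.~Gebken, M.~Ulbrich. Superlinear convergence in nonsmooth optimization via higher-order cutting-plane models. Preprint, 2026.

\bibitem{source} A.~Griewank, T.~Streubel, L.~Lehmann, M.~Radons, R.~Hasenfelder. Piecewise linear secant approximation via algorithmic piecewise differentiation. arXiv:1701.04368.

\bibitem{book} A.~Griewank, A.~Walther. \emph{Evaluating Derivatives}. 2nd ed., SIAM, 2008.

\bibitem{GW} A.~Griewank, A.~Walther. Relaxing kink qualifications and proving convergence rates in piecewise smooth optimization. \emph{SIAM J. Optim.} 29 (2019).

\bibitem{HL} X.~Y. Han, A.~S. Lewis. Survey descent: a multipoint generalization of gradient descent for nonsmooth optimization. \emph{SIAM J. Optim.} 33 (2023).

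\bibitem{JO} D.~H. Jacobson, W.~Oksman. An algorithm that minimizes homogeneous functions of $N$ variables in $N+2$ iterations and rapidly minimizes general functions. \emph{J. Math. Anal. Appl.} 38 (1972).

\bibitem{LOS} C.~Lemar\'echal, F.~Oustry, C.~Sagastiz\'abal. The $\mathcal U$-Lagrangian of a convex function. \emph{Trans. Amer. Math. Soc.} 352 (2000).

\bibitem{LW} A.~S. Lewis, C.~Wylie. A simple Newton method for local nonsmooth optimization. arXiv:1907.11742.

\bibitem{loi} T.~L. Loi. Verdier and strict Thom stratifications in o-minimal structures. \emph{Illinois J. Math.} 42 (1998).

\bibitem{MS} R.~Mifflin, C.~Sagastiz\'abal. A $\mathcal{VU}$-algorithm for convex minimization. \emph{Math. Program.} 104 (2005).

\bibitem{fiction} R.~Mifflin, C.~Sagastiz\'abal. A science fiction story in nonsmooth optimization originating at IIASA. \emph{Doc. Math.}, Extra Volume ISMP (2012).

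\bibitem{open} M.~Radons, L.~Lehmann, T.~Streubel, A.~Griewank. An open Newton method for piecewise smooth functions. arXiv:1808.00213.

\bibitem{RV} D.~Russo, B.~Van Roy. Eluder dimension and the sample complexity of optimistic exploration. \emph{Proc. NIPS}, 2013.

\bibitem{shapiro} A.~Shapiro. On a class of nonsmooth composite functions. \emph{Math. Oper. Res.} 28 (2003).

\bibitem{verdier} J.-L. Verdier. Stratifications de Whitney et th\'eor\`eme de Bertini--Sard. \emph{Invent. Math.} 36 (1976).

\bibitem{VZ} L.~Vesel\'y, L.~Zaj\'i\v{c}ek. Delta-convex mappings between Banach spaces and applications. \emph{Dissertationes Math.} 289 (1989).

\bibitem{ZS} Z.~Zhang, S.~Sra. Linearly convergent algorithms for nonsmooth problems with unknown smooth pieces. Preprint, 2025.

\end{thebibliography}

\end{document}
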